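\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bh}{\boldsymbol h}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\bd}{\boldsymbol d}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bo}{\boldsymbol 0}

\begin{document}

\title{The Product of Linear Forms with Odlyzko's Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_1,\dots,L_n$ be real linear forms in $n$ variables with determinant $\Delta \neq 0$. We prove that $|L_1 \cdots L_n| \leq (4\pi e^{1+\gamma}+o(1))^{-n/2}|\Delta|$ at some non-zero integer point, where $\gamma$ is Euler's constant. The number $4\pi e^{1+\gamma}=60.83\ldots$ replaces the number $32.56\ldots$ obtained by Rogers in 1950, and it is the constant of Odlyzko's unconditional discriminant bound. We prove the corresponding result for complex forms and for products of Euclidean norms. It follows that Minkowski's bound for the least norm in an ideal class holds with Odlyzko's constants, which improves a theorem of Zimmert. We also obtain a smaller constant in Siegel's lemma over number fields of large degree.
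\end{abstract}

\maketitle

\section{Introduction and notation}

One of the oldest problems in the geometry of numbers asks how small a product of $n$ homogeneous linear forms can be made at a non-zero integer point. For real forms of determinant $\Delta$, Minkowski's convex body theorem gives the bound $n!\,n^{-n}|\Delta|$, which is $(e^2+o(1))^{-n/2}|\Delta|$. Blichfeldt \cite{blichfeldt} replaced $e^2=7.38\ldots$ by $2\pi e^{3/2}=28.15\ldots$; see \cite{gl} for the history. To our knowledge, the best asymptotic result has been the following theorem of Rogers.

\begin{thm}[\cite{rogers}] \label{rogers}
Let $\delta>0$, and let $n$ be sufficiently large in terms of $\delta$. If $L_1,\dots,L_n$ are real linear forms in $n$ variables with determinant $\Delta \neq 0$, then some non-zero $\bx \in \Z^n$ satisfies
$$|L_1(\bx) \cdots L_n(\bx)| \leq e^{\delta n} \left( \frac{16e^3}{\pi^2} \right)^{-n/2} |\Delta|.$$
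\end{thm}

Here $16e^3/\pi^2=32.56\ldots$ Mulholland \cite{mulholland} extended the method to complex forms, for which the corresponding constant is $15.77\ldots$

Applied to a number field, any such theorem bounds the least norm in an ideal class from above, and hence the discriminant from below. For these two special cases analytic methods have done better. The unconditional discriminant bound of Odlyzko (see \cite{poitou}, \cite{odlyzko}) has the real and complex constants
$$4\pi e^{1+\gamma}=60.83\ldots, \qquad 4\pi e^{\gamma}=22.38\ldots,$$
where $\gamma$ is Euler's constant. Its proof uses the Euler product of the Dedekind zeta function, which is not available for a single ideal class. Zimmert \cite{zimmert} used only the functional equation and the positivity of the coefficients of a partial zeta function, and he obtained the constants $50.7$ and $19.9$ for ideal classes.
\bigskip

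This leaves the question whether Odlyzko's constants are valid for ideal classes, and more generally for arbitrary linear forms. We show that they are. Our main result is the following.

\begin{thm} \label{main}
For every $\delta>0$ there exists $n_0$ with the following property. Let $n=r_1+2r_2 \geq n_0$, and let $L_1,\dots,L_n$ be linear forms in $n$ variables with determinant $\Delta \neq 0$, consisting of $r_1$ real forms and $r_2$ pairs of complex conjugate forms. Then some non-zero $\bx \in \Z^n$ satisfies
\begin{equation} \label{main:bound}
|L_1(\bx) \cdots L_n(\bx)| \leq e^{\delta n} \left( 4\pi e^{1+\gamma} \right)^{-r_1/2} \left( 4\pi e^{\gamma} \right)^{-r_2} |\Delta|.
\end{equation}
\end{thm}

Let $\Delta_n$ be the critical determinant of the star body $|x_1 \cdots x_n|<1$ in $\R^n$. The case $r_2=0$ says that
$$\liminf_{n \to \infty} \Delta_n^{1/n} \geq 7.799\ldots,$$
where Theorem \ref{rogers} gives $5.706\ldots$ We do not determine this lower limit. It is less than $29.3$, because there are towers of totally real fields with root discriminant less than $858$ \cite{hmr}. Any increase of either constant in (\ref{main:bound}) would improve Odlyzko's unconditional bound. Our result is asymptotic, and we do not compute $n_0$.
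\smallskip

The paper has three further sections. Section 2 derives a sign criterion from a weighted count of lattice points. Section 3 constructs a function to which the criterion applies, and proves a more general form of Theorem \ref{main}. Section 4 contains the applications to ideal classes and to Siegel's lemma.
\bigskip

We now fix notation. Let $m \geq 2$, let $\bd=(d_1,\dots,d_m)$ be a vector of positive integers, and put $n=d_1+\dots+d_m$. Write a point of $\R^n$ as $\bx=(\bx_1,\dots,\bx_m)$ with $\bx_j \in \R^{d_j}$, and let $|\ |$ be the Euclidean norm. For a point $\bx$ and a lattice $\Lambda$ of full rank in $\R^n$ define
$$\cN(\bx)=\prod_{j=1}^m |\bx_j|^{d_j}, \qquad \mu(\Lambda)=\inf \{ \cN(\bx) : \bx \in \Lambda,\ \bx \neq \bo \}.$$
The function $\cN$ is homogeneous of degree $n$. Let
$$T=\Big\{ \bh \in \R^m : \sum_{j=1}^m d_jh_j=0 \Big\}, \qquad \|\bh\|=\max_j |h_j|.$$
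For $\bh \in T$ the map $a_{\bh}\bx=(e^{h_1}\bx_1,\dots,e^{h_m}\bx_m)$ preserves both volume and $\cN$. The dual lattice of $\Lambda$ is denoted by $\Lambda^*$, and the Fourier transform is $\widehat f(\bxi)=\int f(\bx)e^{-2\pi i \bx \cdot \bxi}\,d\bx$. A function on $\R^n$ is {\it rapidly decreasing} if it is continuous and is $O(|\bx|^{-M})$ at infinity for every $M$.

By a {\it kernel} we mean an entire function $G$ which is real on $\R$ and, in each vertical strip of finite width, satisfies $G(\sigma+it)=O(e^{-ct^2})$ for some $c>0$. Then $G^*(s)=G(1-s)$ is also a kernel. Put
$$\Gamma_{\bd}(s)=\prod_{j=1}^m \pi^{-d_js/2}\,\Gamma(d_js/2),$$
and for $y \in \R$ define
\begin{equation} \label{FG}
F_G(y)=\frac{1}{2\pi i} \int_{\Re s=\sigma} G(s)\,\Gamma_{\bd}(s)\,e^{-sy}\,ds.
\end{equation}
This number is real and does not depend on $\sigma>0$.
\smallskip

The proof counts the points of $a_{\bh}\Lambda$ with a radial weight of variable sign. We evaluate the count by Poisson summation and average it over $\bh \in T$. The use of sign conditions on a weight and on its Fourier transform is the linear programming method of Cohn and Elkies \cite{ce}. Integration over $T$ is Hecke's device, which also underlies the functional equation used in \cite{zimmert}. An arbitrary lattice has no unit group to divide by, so we average over large regions of $T$ instead.

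Our weight is modelled on the one used in \cite{openai} to determine the exponential rate of the Cohn--Elkies bound for spheres. From that work we take the idea of deforming the Mellin transform of a Gaussian by a symmetric factor built from a negative part of bounded range and a remote positive part, of setting the signs with a polynomial, and of verifying them at a real saddle point. What is added here is the passage to the unbounded region $\cN(\bx)<1$, and the deformation suited to many blocks of bounded dimension. This deformation contains the factor $1/\cosh(u/2)$ familiar from \cite{poitou}. No result of \cite{openai} is assumed in our proofs.
\bigskip

\section{Weighted counts of lattice points}

We first show that a sign condition on the integrals of a function along the orbits of $T$ determines the sign of its lattice sums on average. For $R \geq 1$ and a bounded measurable function $U$ on $T$, write
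$$M_R[U(\bh)]=\int_T U(\bh)e^{-\|\bh\|/R}\,d\bh \Big/ \int_T e^{-\|\bh\|/R}\,d\bh.$$

\begin{lem} \label{mean}
Let $\Omega$ be a lattice of full rank in $\R^n$ with $\mu(\Omega)>0$. Let $q$ be a real rapidly decreasing function such that $\int_T q(a_{\bh}\bx)\,d\bh \geq 0$ for every non-zero $\bx \in \Omega$. Then
$$\liminf_{R \to \infty} M_R \Big[ \sum_{\bx \in \Omega \setminus \{\bo\}} q(a_{\bh}\bx) \Big] \geq 0.$$
\end{lem}

\begin{proof}
Put $\mu=\mu(\Omega)$. When $\cN(\bx)>0$, define $\bh(\bx) \in T$ by
$$h_j(\bx)=\tfrac1n \log \cN(\bx)-\log|\bx_j|.$$
The $j$-th block of $a_{\bh}\bx$ has length $\cN(\bx)^{1/n}e^{h_j-h_j(\bx)}$. Every $\bh' \in T$ has a coordinate which is at least $\|\bh'\|/n$. Hence for non-zero $\bx \in \Omega$ we have
\begin{equation} \label{distance}
1 \leq e^{\|\bh-\bh(\bx)\|} \leq \mu^{-1}|a_{\bh}\bx|^n.
\end{equation}
In particular, distinct points of $a_{\bh}\Omega$ are at distance at least $\mu^{1/n}$. The number of them in a ball of radius $r \geq 1$ is therefore $O(r^n)$ uniformly in $\bh$, and so
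$$Y=\sup_{\bh \in T} \sum_{\bx \in \Omega \setminus \{\bo\}} \mu^{-1}|a_{\bh}\bx|^n\,|q(a_{\bh}\bx)|<\infty.$$
By (\ref{distance}), the sum in the statement converges absolutely and is bounded by $Y$.

For $z \geq 0$ convexity gives $e^{z/R}-1 \leq e^z/R$. Together with (\ref{distance}) this yields
$$\left| e^{-\|\bh(\bx)\|/R}-e^{-\|\bh\|/R} \right| \leq \frac1R\,e^{-\|\bh\|/R}\,\mu^{-1}|a_{\bh}\bx|^n.$$
In the numerator of the mean, replace the weight $e^{-\|\bh\|/R}$ of the term $q(a_{\bh}\bx)$ by $e^{-\|\bh(\bx)\|/R}$. Absolute convergence is preserved, and the mean changes by at most $Y/R$. The new numerator is
$$\sum_{\bx \in \Omega \setminus \{\bo\}} e^{-\|\bh(\bx)\|/R} \int_T q(a_{\bh}\bx)\,d\bh \geq 0.$$
Thus the original mean is at least $-Y/R$.
\end{proof}

Combining this with Poisson summation gives our criterion.

\begin{lem} \label{criterion}
Let $\Lambda$ be a lattice of determinant $1$ in $\R^n$ with $\mu(\Lambda)>0$, and let $G$ be a kernel. Suppose that $F_{G^*}(y) \geq 0$ for all real $y$, and that $F_G(y) \leq 0$ for all $y \geq \log \mu(\Lambda)$. Then $G(1) \leq G(0)$.
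\end{lem}

\begin{proof}
For real $\tau$ put
\begin{equation} \label{inverse}
k(\tau)=\frac{1}{2\pi i} \int_{\Re s=\sigma} G(s)e^{s\tau}\,ds.
\end{equation}
This is real and independent of $\sigma \in \R$, so $k(\tau)=O(e^{-M|\tau|})$ for every $M$. By Fourier inversion $G(s)=\int_{\R} k(\tau)e^{-s\tau}\,d\tau$. Define
$$f_G(\bx)=\int_{\R} k(\tau) \exp \left( -\pi e^{2\tau/n}|\bx|^2 \right) d\tau.$$
Then $f_G(\bo)=G(0)$. The function $f_G$ is rapidly decreasing, because the exponential in the integrand is $O(|\bx|^{-M}e^{-M\tau/n})$ for every $M>0$. The Fourier transform of this exponential is $e^{-\tau}\exp(-\pi e^{-2\tau/n}|\bxi|^2)$, and the function attached to $G^*$ by (\ref{inverse}) is $e^{\tau}k(-\tau)$. Therefore $\widehat{f_G}=f_{G^*}$. The dual of $a_{\bh}\Lambda$ is $a_{-\bh}\Lambda^*$, so Poisson summation gives
\begin{equation} \label{poisson}
G(0)-G(1)=\sum_{\bx \in \Lambda \setminus \{\bo\}} \big( -f_G(a_{\bh}\bx) \big)+\sum_{\bxi \in \Lambda^* \setminus \{\bo\}} f_{G^*}(a_{-\bh}\bxi)
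\end{equation}
for every $\bh \in T$.

Next we compute the integrals along orbits. Write $\bt \in \R^m$ as $\bh+(\tau/n)(1,\dots,1)$ with $\bh \in T$ and $\tau=\sum d_jt_j$, and normalize $d\bh$ so that $d\bt=d\bh\,d\tau$. For $r>0$ and $\Re s>0$ we have
$$\int_{\R} e^{dst} \exp(-\pi e^{2t}r^2)\,dt=\tfrac12\,\pi^{-ds/2}\,\Gamma(ds/2)\,r^{-ds}.$$
Let $\cN(\bx)>0$. Inserting (\ref{inverse}) with $\sigma>0$ and interchanging the absolutely convergent integrals, we get
\begin{align}
\int_T f_G(a_{\bh}\bx)\,d\bh &= \int_{\R^m} k \Big( \sum_j d_jt_j \Big) \prod_j \exp(-\pi e^{2t_j}|\bx_j|^2)\,d\bt \nonumber \\
&= 2^{-m}F_G(\log \cN(\bx)). \label{hecke}
\end{align}
The same formula holds for $G^*$.

We also need $\mu(\Lambda^*)>0$. By (\ref{distance}) and Mahler's compactness theorem, the lattices $a_{\bh}\Lambda$ form a relatively compact family. So do their duals, and hence there is $c_0>0$ with $|a_{\bh}\bxi| \geq c_0$ for all $\bh \in T$ and all non-zero $\bxi \in \Lambda^*$. No block of such a $\bxi$ vanishes, since otherwise we could expand that block and contract all the others. Taking $\bh=\bh(\bxi)$ now gives $\sqrt m\,\cN(\bxi)^{1/n} \geq c_0$, as needed.

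By (\ref{hecke}) and the hypotheses, Lemma \ref{mean} applies to $-f_G$ on $\Lambda$ and to $f_{G^*}$ on $\Lambda^*$. The mean $M_R$ is invariant under $\bh \mapsto -\bh$. Apply it to (\ref{poisson}) and let $R \to \infty$ to obtain $G(0)-G(1) \geq 0$.
\end{proof}
\bigskip

\section{Proof of Theorem \ref{main}}

The argument works for blocks of any bounded dimension. Let $\psi=\Gamma'/\Gamma$. For an integer $d \geq 1$ put $b_d(u)=(1-e^{-2u/d})^{-1}$, and define $\kappa(d)>0$ by
\begin{equation} \label{kappa}
\log \kappa(d)=\frac d2 \left( \psi \Big( \frac d2 \Big)-\log \pi \right)-\int_0^{\infty} \tanh(u/2)\,e^{-u}\,b_d(u)\,du.
\end{equation}

\begin{thm} \label{blocks}
For every integer $D \geq 1$ and every $\delta>0$ there exists $m_0$ with the following property. If $m \geq m_0$ and $d_1,\dots,d_m \leq D$, then every lattice $\Lambda$ of full rank in $\R^n$ satisfies
$$\mu(\Lambda) \leq e^{\delta m}\,\kappa(d_1) \cdots \kappa(d_m) \det \Lambda.$$
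\end{thm}

We begin by constructing the kernel. Fix $D$ and $0<\varepsilon<1$. We choose three parameters $A$, $\eta$, $B$, in this order, depending only on $D$ and $\varepsilon$. Every condition involving $d$ is imposed for all $1 \leq d \leq D$. We will use the inequalities
\begin{equation} \label{b}
1 \leq b_d(u) \leq 1+\frac{d}{2u}
\end{equation}
and the classical integral for $\psi'$, in the form
\begin{equation} \label{trigamma}
\frac{\partial^2}{\partial s^2} \log \Gamma(ds/2)=\int_0^{\infty} u\,e^{-su}\,b_d(u)\,du \qquad (\Re s>0).
\end{equation}

Choose $A \geq 1$ so that $\int_A^{\infty} e^{-u}b_d(u)\,du \leq \varepsilon$. For $\Re s>0$ let
$$g_d(s)=-\frac{ds}{2} \log \pi+\log \Gamma \Big( \frac{ds}{2} \Big)-\int_0^A \frac{\cosh((s-\frac12)u)-1}{\cosh(u/2)}\,e^{-u}\,b_d(u)\,\frac{du}{u}.$$
The integral is an entire function of $s$, invariant under $s \mapsto 1-s$. Differentiating at $s=1$ gives $g_d'(1) \leq \log \kappa(d)+\varepsilon$. For $\sigma>0$ put
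$$\nu_{\sigma}(u)=\frac{b_d(u)}{u} \left( e^{-\sigma u}-\mathbf 1_{(0,A]}(u)\,e^{-u}\,\frac{\cosh((\sigma-\frac12)u)}{\cosh(u/2)} \right).$$
By (\ref{trigamma}) we have $\Re g_d''(\sigma+it)=\int_0^{\infty} u^2 \cos(tu)\,\nu_{\sigma}(u)\,du$. Since $\Re g_d(\sigma+it)$ is even in $t$, two integrations give
\begin{equation} \label{levy}
g_d(\sigma)-\Re g_d(\sigma+it)=\int_0^{\infty} (1-\cos tu)\,\nu_{\sigma}(u)\,du=I^+(\sigma,t)-I^-(\sigma,t).
\end{equation}
Here $I^{\pm} \geq 0$ are the contributions of the positive and negative parts $\nu_{\sigma}^{\pm}$ of $\nu_{\sigma}$. Observe that
\begin{equation} \label{positive}
\nu_{\sigma}(u) \geq \frac{e^{-\sigma u}-e^{-u}}{u} \geq 0 \qquad (0<\sigma \leq 1).
\end{equation}

The function $\nu_{\sigma}^-$ vanishes outside $(0,A]$, and $\int u^2\nu_{\sigma}^-(u)\,du \to 0$ as $\sigma \to 1$ by bounded convergence. We can therefore choose $0<\eta \leq 1/4$ so that
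\begin{equation} \label{eta1}
I^-(\sigma,t) \leq \tfrac12 \varepsilon t^2 \qquad (0<\sigma \leq 1+4\eta,\ t \in \R),
\end{equation}
and also so that
\begin{equation} \label{eta2}
g_d'(1+2\eta) \leq \log \kappa(d)+2\varepsilon.
\end{equation}
For all $\sigma \geq 1$, (\ref{b}) gives $\nu_{\sigma}^-(u) \leq (A+D)e^{A\sigma}u^{-2}$. Hence, with $C_1=2A(A+D)$,
\begin{equation} \label{negative}
I^-(\sigma,t) \leq C_1e^{A\sigma} \min \{ t^2,|t| \} \qquad (\sigma \geq 1).
\end{equation}

To compensate for $I^-$ when $\sigma>1+4\eta$, we introduce
$$S(s)=e^{-(\frac12+3\eta)B} \int_B^{B+1} \cosh((s-\tfrac12)u)\,du, \qquad \ell(\sigma)=\tfrac{1}{50}e^{\eta B\sigma/2}.$$
We have $S'(1+2\eta) \leq (B+1)e^{1-\eta B}$. So we can choose $B \geq 1$ large enough that
\begin{equation} \label{B}
S'(1+2\eta) \leq \varepsilon, \qquad \ell(\sigma) \geq 2\varepsilon^{-1}C_1^2e^{2A\sigma} \quad (\sigma \geq 1).
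\end{equation}
Finally, define
$$\varphi_d(s)=g_d(s)+\varepsilon(s-\tfrac12)^2+S(s), \qquad V(\sigma)=1+\sigma^{-2}+S''(\sigma).$$
Note that $S''(\sigma)>0$, so $V(\sigma) \geq 1$. From (\ref{eta2}) and (\ref{B}) we get
\begin{equation} \label{slope}
\varphi_d'(1+2\eta) \leq \log \kappa(d)+5\varepsilon.
\end{equation}

\begin{lem} \label{estimates}
There are constants $c,C>0$, depending only on $D$ and $\varepsilon$, such that for all $d \leq D$, $\sigma>0$ and $t \in \R$,
\begin{equation} \label{decay}
\varphi_d(\sigma)-\Re \varphi_d(\sigma+it) \geq c \log \left( 1+V(\sigma)t^2 \right),
\end{equation}
\begin{equation} \label{derivatives}
2cV(\sigma) \leq \varphi_d''(\sigma) \leq CV(\sigma), \qquad |\varphi_d'''(\sigma+it)| \leq CV(\sigma)^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
The constants implied by $\ll$ and $\gg$ in this proof depend only on $D$ and $\varepsilon$. Let $J$ be the left side of (\ref{decay}). By (\ref{levy}), $J=I^+-I^-+\varepsilon t^2+J_S$, where
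$$J_S=e^{-(\frac12+3\eta)B} \int_B^{B+1} \cosh((\sigma-\tfrac12)u)\,(1-\cos tu)\,du \geq 0.$$
We claim that
\begin{equation} \label{dominate}
J \geq I^++\tfrac12 \varepsilon t^2+\tfrac12 J_S.
\end{equation}
For $\sigma \leq 1+4\eta$ this follows from (\ref{eta1}). Let $\sigma>1+4\eta$. Then $\sigma-1-3\eta \geq \eta\sigma/2$, because $\eta \leq 1/4$. Moreover
$$\int_B^{B+1} (1-\cos tu)\,du \geq 1-\left| \frac{\sin(t/2)}{t/2} \right| \geq \frac{1}{25} \min \{ t^2,1 \},$$
and so
\begin{equation} \label{shell}
J_S \geq \ell(\sigma) \min \{ t^2,1 \} \qquad (\sigma>1+4\eta).
\end{equation}
If $|t| \leq 1$, then (\ref{negative}), (\ref{B}) and (\ref{shell}) give $I^- \leq \frac12 J_S$. If $|t|>1$, they give
$$I^- \leq C_1e^{A\sigma}|t| \leq \tfrac12 \varepsilon t^2+\tfrac12 \varepsilon^{-1}C_1^2e^{2A\sigma} \leq \tfrac12 \varepsilon t^2+\tfrac12 J_S.$$
This proves (\ref{dominate}).

To deduce (\ref{decay}), we use
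$$\log(1+V(\sigma)t^2) \leq t^2+\log(1+t^2/\sigma^2)+\log(1+S''(\sigma)t^2)$$
and show that each term on the right is $\ll J$. For the first term this is clear from (\ref{dominate}), and so it is for the second when $\sigma \geq 1$. When $\sigma<1$, combine (\ref{positive}) with the identity
$$\int_0^{\infty} (1-\cos tu)\,e^{-\sigma u}\,\frac{du}{u}=\tfrac12 \log(1+t^2/\sigma^2)$$
to get $\log(1+t^2/\sigma^2) \leq 2I^++t^2 \ll J$.

For the third term there are three cases. If $\sigma \leq 1+4\eta$, then $S''(\sigma) \ll 1$ and the term is $\ll t^2$. If $|t| \leq 1/(B+1)$, then $S''(\sigma)t^2 \leq 3J_S$, since $1-\cos z \geq z^2/3$ for $|z| \leq 1$. In the remaining case the term is at most $\log(1+S''(\sigma))+t^2 \ll \sigma+t^2$, while $J_S \gg \ell(\sigma) \gg \sigma$ by (\ref{shell}). This proves (\ref{decay}). Letting $t \to 0$ in (\ref{decay}) gives the lower bound for $\varphi_d''(\sigma)$.

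For the upper bounds let $k \in \{2,3\}$ and $s=\sigma+it$. By (\ref{b}) and (\ref{trigamma}), the $k$-th derivative of $\log \Gamma(ds/2)$ is $\ll 1+\sigma^{-k}$. The $k$-th derivative of the integral in the definition of $g_d$ is $\ll e^{A\sigma}$. This is $\ll V(\sigma)$, since $S''(\sigma) \geq \ell(\sigma) \geq e^{A\sigma}$ for $\sigma>1+4\eta$. Also $|S^{(k)}(s)| \leq (B+1)^{k-2}S''(\sigma)$. Altogether $|\varphi_d^{(k)}(s)| \ll \sigma^{-k}+V(\sigma) \ll V(\sigma)^{k/2}$.
\end{proof}

Given $d_1,\dots,d_m \leq D$, put $\Phi=\varphi_{d_1}+\dots+\varphi_{d_m}$. By (\ref{derivatives}) we have $\Phi''(\sigma) \geq 2cm(1+\sigma^{-2})$. Hence $\Phi'$ is an increasing bijection from $(0,\infty)$ onto $\R$. The next lemma determines the sign of an integral of type (\ref{FG}) at the point $y=\Phi'(\sigma)$.

\begin{lem} \label{saddle}
Let $\sigma_0 \geq 0$, and let $Q$ be a real polynomial with no zero in $[\sigma_0,\infty)$. There exists $m_1$, depending only on $D$, $\varepsilon$, $Q$ and $\sigma_0$, such that for $m \geq m_1$ and every positive $\sigma \geq \sigma_0$ the real number
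$$\frac{1}{2\pi i} \int_{\Re s=\sigma} Q(s)\,e^{\Phi(s)-s\Phi'(\sigma)}\,ds$$
is non-zero and has the sign of $Q(\sigma)$.
\end{lem}

\begin{proof}
Substitute $s=\sigma+it$ with $t=z/\sqrt{mV(\sigma)}$. The number in question becomes a positive multiple of $Q(\sigma)\int_{\R} Z(z)\,dz$, where
$$Z(z)=\frac{Q(\sigma+it)}{Q(\sigma)} \exp \left( \Phi(\sigma+it)-\Phi(\sigma)-it\Phi'(\sigma) \right).$$
The complex roots $\zeta$ of $Q$ lie at distance at least some $\rho>0$ from $[\sigma_0,\infty)$. We have
$$\frac{Q(\sigma+it)}{Q(\sigma)}=\prod_{\zeta} \left( 1+\frac{it}{\sigma-\zeta} \right), \qquad |t| \leq \frac{|z|}{\sqrt m}.$$
Thus (\ref{decay}) gives
$$|Z(z)| \leq (1+|z|/\rho)^{\deg Q}\,(1+z^2/m)^{-cm}.$$
The right side is non-increasing in $m$, and it is integrable once $2cm>\deg Q+1$. So for large $m$ all the functions $Z$ have a common integrable majorant.

Put $\beta=\Phi''(\sigma)/(mV(\sigma))$, so that $2c \leq \beta \leq C$. By Taylor's formula and (\ref{derivatives}),
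$$\left| \Phi(\sigma+it)-\Phi(\sigma)-it\Phi'(\sigma)+\tfrac12 \beta z^2 \right| \leq \frac{C|z|^3}{6\sqrt m}.$$
Therefore $Z(z)-e^{-\beta z^2/2} \to 0$ as $m \to \infty$, uniformly for bounded $z$ and uniformly in $\sigma$ and $\bd$. It follows that $\int_{\R} Z(z)\,dz=\sqrt{2\pi/\beta}+o(1)$, again uniformly in $\sigma$ and $\bd$. The integral is real because $Z(-z)=\overline{Z(z)}$, and so it is positive for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blocks}]
We may assume that $\delta<1$ and $\mu(\Lambda)>0$. By homogeneity we may also assume that $\det \Lambda=1$. Carry out the construction above with $\varepsilon=\delta/5$, and put
$$E(s)=e^{\Phi(s)}/\Gamma_{\bd}(s).$$
The gamma factors cancel. Thus $E$ extends to an entire function, which is positive on $\R$ and satisfies $E(1-s)=E(s)$. In a vertical strip of finite width $S$ is bounded, and the real part of the integral in the definition of $g_d$ is $O(1+|t|)$, because $\int_0^{\infty}(1-\cos tu)u^{-2}\,du=\pi|t|/2$. So in such a strip
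$$\log|E(\sigma+it)|=-\varepsilon mt^2+O(m(1+|t|)).$$
Hence $G(s)=P(s)E(s)$ is a kernel, where we take
$$P(s)=(1+\eta-s)\left( s^2+\tfrac12 \eta \right).$$
We have $G(s)\Gamma_{\bd}(s)=P(s)e^{\Phi(s)}$ and $G^*(s)\Gamma_{\bd}(s)=P(1-s)e^{\Phi(s)}$.

The polynomial $P(1-s)$ is positive on $[0,\infty)$, and $P(s)$ is negative on $[1+2\eta,\infty)$. Apply Lemma \ref{saddle} to both, and recall that $\Phi'$ is an increasing bijection onto $\R$. If $m$ is large enough in terms of $D$ and $\varepsilon$, we obtain
$$F_{G^*}(y)>0 \quad (y \in \R), \qquad F_G(y)<0 \quad (y \geq \Phi'(1+2\eta)).$$
On the other hand,
$$G(1)-G(0)=\big( P(1)-P(0) \big) E(0)=\tfrac12 \eta E(0)>0.$$
If $\log \mu(\Lambda) \geq \Phi'(1+2\eta)$, this contradicts Lemma \ref{criterion}. Therefore, by (\ref{slope}),
$$\log \mu(\Lambda)<\Phi'(1+2\eta) \leq \sum_{j=1}^m \log \kappa(d_j)+\delta m,$$
which is the required bound.
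\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $d=1$ and $d=2$ the integral in (\ref{kappa}) equals, respectively,
$$\int_0^{\infty} \frac{du}{4\cosh^2(u/2)}=\frac12 \qquad \text{and} \qquad \int_0^{\infty} \frac{du}{e^u+1}=\log 2.$$
Since $\psi(1/2)=-\gamma-2\log 2$ and $\psi(1)=-\gamma$, we find
$$\kappa(1)=\left( 4\pi e^{1+\gamma} \right)^{-1/2}, \qquad \kappa(2)=\left( 2\pi e^{\gamma} \right)^{-1}.$$
Map $\Z^n$ to $\R^{r_1} \times \CC^{r_2}=\R^n$ by the real forms and one form from each conjugate pair. The image is a lattice of determinant $2^{-r_2}|\Delta|$. Take $r_1$ blocks of dimension $1$ and $r_2$ blocks of dimension $2$, so that $n/2 \leq m \leq n$. The value of $\cN$ at the image of $\bx$ is $|L_1(\bx) \cdots L_n(\bx)|$. By Theorem \ref{blocks}, with $D=2$ and with $\delta/2$ in place of $\delta$, the infimum of these values over non-zero $\bx$ is strictly less than the right side of (\ref{main:bound}) for large $n$.
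\end{proof}
\bigskip

\section{Corollaries}

In this section $K$ is a number field of degree $n$, with $r_1$ real places, $r_2$ complex places, ring of integers $O_K$ and discriminant $\cD_K$. The first corollary replaces the constants $50.7$ and $19.9$ of \cite{zimmert} by $60.83\ldots$ and $22.38\ldots$

\begin{cor} \label{ideals}
Let $\delta>0$, and let $n$ be sufficiently large in terms of $\delta$. Then every ideal class of $K$ contains an integral ideal $\mathfrak a$ with
$$N(\mathfrak a) \leq e^{\delta n} \left( 4\pi e^{1+\gamma} \right)^{-r_1/2} \left( 4\pi e^{\gamma} \right)^{-r_2} |\cD_K|^{1/2}.$$
\end{cor}

\begin{proof}
Take an integral ideal $\mathfrak b$ in the inverse class. In a $\Z$-basis of $\mathfrak b$, the embeddings of $K$ into $\CC$ are linear forms with $|\Delta|=N(\mathfrak b)|\cD_K|^{1/2}$, and their product is the field norm. Let $x \in \mathfrak b$ be the element supplied by Theorem \ref{main}, and put $\mathfrak a=x\mathfrak b^{-1}$.
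\end{proof}

Since $N(\mathfrak a) \geq 1$, Corollary \ref{ideals} contains the asymptotic form of Odlyzko's unconditional bound. That bound thus has a proof which uses neither an Euler product nor the zeros of a zeta function.
\smallskip

Blocks of larger dimension lead to Siegel's lemma. Let $\cH$ be the absolute multiplicative height on $K^M$, formed with the maximum norm at the finite places and the Euclidean norm at the infinite places. For a subspace $W$ of $K^M$, let $\cH(W)$ be the height of its vector of Grassmann coordinates. The theorem of Bombieri and Vaaler \cite{bv} shows that a subspace $W$ of dimension $w$ contains a non-zero point of height at most a constant times $|\cD_K|^{1/(2n)}\cH(W)^{1/w}$. We obtain the following value of the constant in large degree. Put $\alpha_d=\kappa(d)^{1/d}$.

\begin{cor} \label{siegel}
Let $w \geq 1$ and $\delta>0$, and let $n$ be sufficiently large in terms of $w$ and $\delta$. Then for every $M \geq w$, each $w$-dimensional subspace $W$ of $K^M$ contains a non-zero point $\bx$ with
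$$\cH(\bx) \leq e^{\delta}\,\alpha_w^{r_1/n} \left( \frac{\alpha_{2w}}{\sqrt 2} \right)^{2r_2/n} |\cD_K|^{1/(2n)}\,\cH(W)^{1/w}.$$
\end{cor}

\begin{proof}
Embed $W \cap O_K^M$ in $(\R^M)^{r_1} \times (\CC^M)^{r_2}$, with the standard Euclidean structure. The image is a lattice $\Lambda$ of full rank in the orthogonal sum of the completions of $W$ at the infinite places. These are $r_1$ blocks of real dimension $w$ and $r_2$ blocks of real dimension $2w$. By a formula of Schmidt \cite{schmidt} (see also Theorem 2 of \cite{thunder}), written in our normalization,
$$\det \Lambda=\left( 2^{-r_2}|\cD_K|^{1/2} \right)^w \cH(W)^n.$$
For a non-zero $\bx \in W \cap O_K^M$ the finite places contribute a factor at most $1$ to the height, so $\cH(\bx)^{wn} \leq \cN(\bx)$. Apply Theorem \ref{blocks} with $D=2w$ and with $\delta/2$ in place of $\delta$, and take $wn$-th roots.
\end{proof}

For comparison, the sphere packing bound of \cite{openai} shows that Hermite's constant in dimension $k$ is at most $(1+o(1))k/\pi^2$. Together with the inequality of the arithmetic and geometric means, it gives Corollary \ref{siegel} with $\sqrt w/\pi$ in place of both $\alpha_w$ and $\alpha_{2w}/\sqrt 2$. Our constants are smaller for every $w$. Indeed, $\psi(d/2)<\log(d/2)$ and $b_d(u)>d/(2u)$, while Wallis' product gives
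$$\int_0^{\infty} \tanh(u/2)\,e^{-u}\,\frac{du}{u}=\log \frac{\pi}{2}.$$
Substituting these in (\ref{kappa}) shows that $\alpha_d<\sqrt d/\pi$ for all $d$. For example, $\alpha_2=0.298\ldots$, whereas $\sqrt 2/\pi=0.450\ldots$

\end{document}
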